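\documentclass[english,a4paper,abstract=true]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\um}{\underline{m}}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Critical sets of harmonic morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Clifford systems define quadratic harmonic morphisms to $\R^n$. The co-dimensions of their critical sets are the multiples of a Radon--Hurwitz number $\um(n)$, which grows like $2^{n/2}$. We prove that no other co-dimension occurs for any harmonic morphism between real analytic manifolds with co-domain of dimension $n\geq2$. For smooth metrics we deduce that a non-constant harmonic morphism $M^m\to N^n$ is a submersion whenever $m<\um(n)$. In the same range, and for $n\geq3$, every harmonic morphism $\R^m\to\R^n$ is affine. These ranges are optimal for every $n$. The bound known previously was linear in $n$.
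\end{abstract}

\section{Introduction}

A smooth map $\varphi\colon(M,g)\to(N,h)$ of Riemannian manifolds is a \emph{harmonic morphism} if $u\circ\varphi$ is harmonic for every harmonic function $u$ on an open subset of $N$. By the theorem of Fuglede \cite{Fug78} and Ishihara \cite{Ish79} these are exactly the harmonic maps that are weakly horizontally conformal. In particular $d\varphi$ is at each point either surjective or zero, and we call
$$C_\varphi=\{x\in M\mid d\varphi(x)=0\}$$
the \emph{critical set}. Throughout, $M$ and $N$ are connected, $m=\dim M$, and $n=\dim N\geq2$.
\medbreak

Outside of $C_\varphi$ a harmonic morphism produces minimal submanifolds. Its fibres are minimal if $n=2$ \cite{BE81}, and Riedler \cite{Rie26} has shown that for every $n$ it pulls back minimal submanifolds of co-dimension $2$ to minimal submanifolds. Since these are statements about submersions, one would like to know when critical points can occur and how large $C_\varphi$ can be. At a critical point $\varphi$ is modelled on a polynomial. The problem is therefore tied to the first question in the classification of polynomial harmonic morphisms: \emph{for which $(m,n)$ is there a non-linear one from $\R^m$ to $\R^n$?}

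In degree $2$ this was answered by Ou and Wood \cite{OW96,Ou97}. The quadratic examples are built from Clifford systems, and they exist precisely if $m\geq\um(n)$, where $\um(n)$ is the number in Table~\ref{table}. In arbitrary degree the following restriction is known.

\begin{theorem}[\cite{Bai83,ABB99}, see Chapter 5 of \cite{BW03}]\label{thm: old}
If a non-constant harmonic morphism $M^m\to N^n$ has a critical point, then $m\geq2n-2$. Equality requires $n\in\{2,3,5,9\}$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{c|cccccccccccccc}
$n$ &2&3&4&5&6&7&8&9&10&11&12&$\cdots$&20\\\hline
$2n-2$ &2&4&6&8&10&12&14&16&18&20&22&$\cdots$&38\\
$\um(n)$ &2&4&8&8&16&16&16&16&32&64&128&$\cdots$&2048
\end{tabular}
\caption{The bound of Theorem~\ref{thm: old} and the numbers $\um(n)$. One has $\um(n+8)=16\,\um(n)$.}\label{table}
\end{table}

In this article we close the gap between the two rows of the table. Our main result determines all possible co-dimensions of the critical set. It applies to every harmonic morphism between real analytic Riemannian manifolds, as such a map is itself analytic.

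\begin{theorem}\label{thm: analytic}
Let $\varphi\colon M^m\to N^n$ be a non-constant, real analytic, weakly horizontally conformal map of real analytic Riemannian manifolds. Then at each of its points $C_\varphi$ has co-dimension a positive multiple of $\um(n)$.
\end{theorem}

Every positive multiple is realised by a Clifford system. Already for $n=2$ the theorem has content: the critical set has even co-dimension, as it does for holomorphic functions. Thus there are no isolated critical points if $m$ is odd.

Passing to the polynomial model we obtain a statement for smooth metrics, as well as a Bernstein theorem.

\begin{theorem}\label{thm: smooth}
Let $\varphi\colon M^m\to N^n$ be a non-constant harmonic morphism of smooth Riemannian manifolds.
\begin{enumerate}[label=(\roman*)]
\item If $m<\um(n)$ then $\varphi$ is a submersion, and so a fibre bundle if $M$ is closed.
\item If $m=\um(n)$ then $C_\varphi$ is discrete.
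\item If $m>\um(n)$ then $C_\varphi$ is covered by countably many smooth submanifolds of co-dimension $\um(n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm: bernstein}
Let $n\geq3$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item Every harmonic morphism $\R^m\to\R^n$ is affine.
\item $m<\um(n)$.
\end{enumerate}
\end{theorem}

\begin{example}
The quaternionic product $\mathbb H^3\to\mathbb H$, $(x,y,z)\mapsto xyz$, is a cubic harmonic morphism. It is critical where two of the factors vanish, which is a set of co-dimension $8=\um(4)$. The map $\mathbb H\times\operatorname{Im}\mathbb H\to\operatorname{Im}\mathbb H$, $(x,w)\mapsto xw\bar x$, is critical along $\{x=0\}$, of co-dimension $4=\um(3)$.
\end{example}

\begin{remark}
No such restrictions hold for general polynomial maps. For all $m\geq n+4$ there are polynomial maps $\R^m\to\R^n$ with an isolated and topologically non-trivial critical point \cite{CL75}.
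\end{remark}

For the construction of minimal cones and of minimal submanifolds of spheres, the most useful harmonic morphisms are the homogeneous polynomials that are submersive away from the origin. For instance Gudmundsson and Munn \cite{GM24} obtain closed minimal submanifolds as zero sets of $(\lambda,\mu)$-eigenfunctions for which $0$ is a regular value. On a round sphere these functions are the restrictions of homogeneous polynomial harmonic morphisms to $\C$ \cite{Rie25}. We show:

\begin{corollary}\label{cor: spheres}
\begin{enumerate}[label=(\roman*)]
\item There is a homogeneous polynomial harmonic morphism $\R^m\to\R^n$ with critical set $\{0\}$ if and only if $\um(n)$ divides $m$. If $n\geq3$ its degree is even.
\item If $0$ is a regular value of a non-constant $(\lambda,\mu)$-eigenfunction on an even dimensional round sphere, then the function is linear and its zero set is a great sphere.
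\end{enumerate}
\end{corollary}
\medbreak

The proof of Theorem~\ref{thm: analytic} has two parts. In the first we restrict $\varphi$ to a slice transverse to $C_\varphi$, where it has an isolated critical point. We prove that the real Milnor fibre of this restriction is homotopy equivalent to the Milnor fibre of a \emph{holomorphic} function, namely the complexification of $\varphi_1+i\varphi_2$. A'Campo's theorem on the monodromy \cite{AC73} then shows, for $n\geq3$, that the gradients of the components have index $1$.

The second part concerns maps $P$ to $\R^n$ with this property. We write $P_a=\langle a,P\rangle$ for $a\in S^{n-1}$.

\begin{theorem}\label{thm: ALP}
Let $B\subset\R^m$ be a closed ball about $0$ and let $P\colon B\to\R^n$, $n\geq2$, be a $C^1$ map. Suppose there is a constant $K$ such that
\begin{equation}\label{eq: loj}
\nabla P_a(x)\neq0,\qquad \|P(x)\|\leq K\,\|x\|\,\|\nabla P_a(x)\|
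\end{equation}
for all $a\in S^{n-1}$ and $x\neq0$. If $\nabla P_1$ has index $\pm1$ at the origin, then $\um(n)$ divides $m$.
\end{theorem}

For quadratic $P$ this is the theorem of Adams, Lax and Phillips \cite{ALP65} on linear spaces of invertible symmetric matrices. Adams' work on vector fields on spheres gives the conclusion up to a factor of $2$. In \cite{ALP65} this factor is gained from the fact that symmetric matrices have real eigenvalues. We gain it from the fact that certain time-dependent gradient flows have no periodic orbits.

Several of the ideas have precedents. Complexification was applied to horizontally conformal polynomials in \cite{ABB99}, and Milnor fibrations of harmonic morphisms were considered in \cite{BO97}. A'Campo's theorem has recently been used to exclude critical points of pluriharmonic maps \cite{KZ26,ZW26}. Our finite dimensional reduction of a periodic problem is in the spirit of Conley and Zehnder \cite{CZ83}, and the use of K-theory on an equivariant reduction is in the spirit of Furuta \cite{Fur01}.

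\subsection*{Structure of the article}
Section~\ref{sec: prelim} collects the results we quote on harmonic morphisms and Milnor fibrations. Section~\ref{sec: milnor} compares the real and complex Milnor fibres. Theorem~\ref{thm: ALP} is proven in Section~\ref{sec: ALP}, and the other statements of this introduction in Section~\ref{sec: proofs}. Appendix~\ref{app} contains a computation in K-theory that is needed in Section~\ref{sec: ALP}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Harmonic morphisms and Clifford systems}

Our general reference is \cite{BW03}.

\begin{defn}
A smooth map $\varphi\colon(M,g)\to(N,h)$ is \emph{weakly horizontally conformal} if there is a function $\lambda\geq0$ on $M$, the \emph{conformality factor}, such that
\begin{equation}\label{eq: whc}
g(\nabla(u\circ\varphi),\nabla(v\circ\varphi))=\lambda^2\,h(\nabla u,\nabla v)\circ\varphi
\end{equation}
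for all locally defined smooth functions $u,v$ on $N$.
\end{defn}

Then $C_\varphi=\{\lambda=0\}$. We extend metrics complex bilinearly, so that (\ref{eq: whc}) also holds for complex valued functions. The symbol $\|\cdot\|$ denotes the euclidean or hermitian norm of a vector and the operator norm of a linear map.

The \emph{order} of $\varphi$ at $x$ is the degree of the first non-zero term in its Taylor expansion in charts centred at $x$ and $\varphi(x)$. This term is the \emph{symbol} of $\varphi$ at $x$.

\begin{theorem}[\cite{Fug78}]\label{thm: symbol}
A non-constant harmonic morphism has finite order at every point $x$, and its symbol $T_xM\to T_{\varphi(x)}N$ is a harmonic morphism.
\end{theorem}

\begin{theorem}[\cite{ABB99}]\label{thm: ABB}
For $n\geq3$ all harmonic morphisms $\R^m\to\R^n$ are polynomial.
\end{theorem}

The Radon--Hurwitz numbers we use are
$$\delta(n)=2^{\#\{0<s<n\ \mid\ s\equiv0,1,2,4\bmod8\}},\qquad \um(n)=2\,\delta(n-1).$$
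Thus $\um(n)=\delta(n)$ if $n\equiv1,2,3,5\bmod8$, and $\um(n)=2\delta(n)$ otherwise.

\begin{example}\label{ex: clifford}
A \emph{Clifford system} on $\R^c$ consists of symmetric matrices $A_1,...,A_n$ with $A_iA_j+A_jA_i=2\delta_{ij}\,\mathrm{id}$. It exists if and only if $\um(n)$ divides $c$. For any $k\geq0$ the map
$$\R^k\times\R^c\to\R^n,\qquad(s,x)\mapsto(\langle x,A_1x\rangle,...,\langle x,A_nx\rangle)$$
is a harmonic morphism with critical set $\R^k\times\{0\}$, see \cite{OW96,Ou97}.
\end{example}

\subsection{Milnor fibrations}

Let $B_\epsilon\subset\R^m$ and $B^\C_\epsilon\subset\C^m$ be the closed balls of radius $\epsilon$ about $0$. We consider two kinds of germs:
\begin{enumerate}[label=$\bullet$]
\item a real analytic $P\colon(\R^m,0)\to(\R^n,0)$, $n\geq2$, that is submersive away from $0$, with fibres $F_\epsilon(y)=B_\epsilon\cap P^{-1}(y)$;
\item a non-zero holomorphic $f\colon(\C^m,0)\to(\C,0)$, with fibres $F^\C_\epsilon(y)=B^\C_\epsilon\cap f^{-1}(y)$. Its critical points need not be isolated.
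\end{enumerate}

\begin{theorem}[\cite{Mil68,HL73,Le77}]\label{thm: fibration}
In both cases the following holds for all sufficiently small $0<\epsilon'<\epsilon$.
\begin{enumerate}
\item There is an $\eta=\eta(\epsilon)>0$ such that the fibres of radius $\epsilon$ over $\{0<\|y\|\leq\eta\}$ contain no critical points and form a locally trivial bundle of compact manifolds with boundary. For $P$ the bundle of boundaries extends over $y=0$.
\item For sufficiently small $y\neq0$ the inclusion of the fibre of radius $\epsilon'$ into the fibre of radius $\epsilon$ is a homotopy equivalence.
\end{enumerate}
\end{theorem}

These fibres are the \emph{Milnor fibres}. For a self-map $T$ of such a fibre we write $\Lambda(T)$ for its Lefschetz number. We write $\ind\nabla P_1$ for the degree of $\nabla P_1/\|\nabla P_1\|$ on a small sphere about $0$.

\begin{theorem}[\cite{AC73,Le78}]\label{thm: acampo}
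Let $T$ be the monodromy of $f$ around a small circle. Its eigenvalues on the homology of the Milnor fibre are roots of unity. If $df(0)=0$ then $\Lambda(T)=0$.
\end{theorem}

\begin{theorem}[\cite{ADD12}]\label{thm: ADD}
The Milnor fibre $F$ of $P$ satisfies $\chi(F)=1-\ind\nabla P_1$ if $m$ is even, and $\chi(F)=1$ if $m$ is odd.
\end{theorem}

Finally we need Thom's condition at a generic point of a submanifold.

\begin{lemma}\label{lemma: thom}
Let $u(s,z)\not\equiv0$ be holomorphic on a polydisc about $0$ in $\C^k\times\C^c$, with $u(s,0)\equiv0$. Then for an open and dense set of real $s_0$ near $0$ one has
$$\|\partial_su\|=o(\|du\|)\qquad\text{as }(s,z)\to(s_0,0)\text{ in }\C^k\times\C^c.$$
\end{lemma}
\begin{proof}
By \cite{HL73,Hir77} the set $u^{-1}(0)$ has a complex analytic stratification satisfying Thom's condition: if points $p_j\notin u^{-1}(0)$ converge to a point of a stratum, then every limit of $\ker du(p_j)$ contains the tangent space of that stratum. Outside of a proper analytic subset, $\{z=0\}$ lies in a single stratum. This gives the estimate where $u\neq0$, and by continuity everywhere. A proper analytic subset meets $\R^k$ in a closed set without interior.
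\end{proof}

\section{The Milnor fibre of a horizontally conformal map}\label{sec: milnor}

\subsection{Transverse slices}

Horizontal conformality is lost on restriction to a slice. The next definition records what survives.

\begin{defn}
A real analytic germ $P\colon(\R^m,0)\to(\R^n,0)$ with $m\geq1$, $n\geq2$ and $dP(0)=0$ is \emph{admissible} if the following hold near $0$.
\begin{enumerate}[label=(A\arabic*)]
\item $0<\|dP(x)\|\leq2\|\nabla P_a(x)\|$ for all real $x\neq0$ and all $a\in S^{n-1}$.
\item The holomorphic extension $f$ of $P_1+iP_2$ to $\C^m$ satisfies
$$\Big|\sum_j(\partial_jf)^2\Big|\leq\frac12\sum_j|\partial_jf|^2.$$
\end{enumerate}
\end{defn}

By (A1) the germ is submersive away from $0$. Note that (A2) is required at complex points as well.

\begin{proposition}\label{prop: slice}
Let $\varphi$ be as in Theorem~\ref{thm: analytic}, and suppose $C_\varphi$ has co-dimension $c$ at one of its points. Then $c\geq1$ and there is an admissible germ $(\R^c,0)\to(\R^n,0)$.
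\end{proposition}
\begin{proof}
$C_\varphi$ is a proper analytic subset of $M$, so $c\geq1$. After moving to a nearby point and shrinking $M$ we may assume that $C_\varphi$ is a connected analytic submanifold of co-dimension $c$. The map $\varphi$ is constant on it.

Take analytic coordinates $y$ on $N$, centred at $\varphi(C_\varphi)$, with $h_{ij}(0)=\delta_{ij}$. The problem
$$\sum_{ij}h^{ij}\,\partial_iw\,\partial_jw=0,\qquad w|_{\{y_2=0\}}=y_1,\qquad\partial_2w(0)=i$$
is non-characteristic, so it has an analytic solution by the Cauchy--Kovalevskaya theorem. We replace $y_1,y_2$ by the real and imaginary parts of $w$. This preserves $h_{ij}(0)=\delta_{ij}$. By (\ref{eq: whc}) the function $\phi=\varphi_1+i\varphi_2$ now satisfies
\begin{equation}\label{eq: null}
\sum_{ij}g^{ij}\,\partial_i\phi\,\partial_j\phi=0.
\end{equation}

Choose analytic coordinates $(s,x)\in\R^{m-c}\times\R^c$ on $M$ with $C_\varphi=\{x=0\}$. Extend $g^{ij}$, $\varphi_j$ and $\phi$ holomorphically; equation~(\ref{eq: null}) remains valid. None of the functions $\varphi_1,...,\varphi_n,\phi$ vanishes identically. By Lemma~\ref{lemma: thom} we can move the origin along $C_\varphi$ so that
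\begin{equation}\label{eq: thom}
\|\partial_su\|=o(\|du\|)\quad\text{at the origin, for each }u\in\{\varphi_1,...,\varphi_n,\phi\}.
\end{equation}
A linear change of coordinates that preserves $\{x=0\}$ does not affect (\ref{eq: thom}). We use one to arrange $g_{ij}(0)=\delta_{ij}$.

Put $P(x)=\varphi(0,x)$. At real points (\ref{eq: whc}) gives $\|d\varphi_a\|=(1+o(1))\lambda$, uniformly in $a\in S^{n-1}$. By (\ref{eq: thom}) then $\|\partial_s\varphi\|=o(\lambda)$, and hence
$$\|\nabla P_a(x)\|=(1+o(1))\,\lambda(0,x).$$
Since $\lambda(0,x)>0$ for $x\neq0$, this proves (A1). At complex points (\ref{eq: null}) gives $\sum_j(\partial_j\phi)^2=o(\|d\phi\|^2)$. By (\ref{eq: thom}) the derivatives with respect to $s$ may be dropped from both sides. This proves (A2).
\end{proof}

\subsection{Real and complex fibres}

Condition (A2) says that $df$ is uniformly surjective on \emph{real} vectors, even at complex points. One can therefore shrink the imaginary part of a point while staying on a level set of $f$.

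\begin{lemma}\label{lemma: retract}
Let $f$ be a non-zero holomorphic germ with $f(0)=0$ that satisfies the inequality in (A2). Let $\epsilon>0$ be small and $t\neq0$. Then there is a homotopy
$$r_\tau\colon F^\C_\epsilon(t)\to F^\C_{4\epsilon}(t),\qquad\tau\in[0,1],$$
such that $r_0$ is the inclusion, $r_1$ takes values in $\R^m$, and all $r_\tau$ fix the real points.
\end{lemma}
\begin{proof}
Let $z$ be a point near $0$ with $f(z)\neq0$, so that $\xi=(\partial_jf(z))_j\neq0$. Consider the real linear map $A_z=df(z)|_{\R^m}\colon\R^m\to\C$. The Gram matrix of $\operatorname{Re}\xi,\operatorname{Im}\xi$ has eigenvalues
$$\frac12\Big(\|\xi\|^2\pm\Big|\sum_j\xi_j^2\Big|\Big)\geq\frac14\|\xi\|^2.$$
So $R_z=A_z^T(A_zA_z^T)^{-1}\colon\C\to\R^m$ is a right inverse of $A_z$. It is smooth in $z$ and $\|R_z\|\leq2/\|\xi\|$.

Given $z_0\in F^\C_\epsilon(t)$ put $v=\operatorname{Im}z_0$ and solve
$$\dot z=-iv+R_z\big(i\,df(z)v\big),\qquad z(0)=z_0.$$
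As $df(z)$ is complex linear we have $df(z)\dot z=0$, so $f(z(\tau))=t$. Moreover $\|\dot z\|\leq3\|v\|\leq3\epsilon$. The solution thus stays in the compact set $F^\C_{4\epsilon}(t)$ and exists on $[0,1]$. Since $R_z$ takes real values, $\operatorname{Im}z(\tau)=(1-\tau)v$. Set $r_\tau(z_0)=z(\tau)$.
\end{proof}

In the following we identify $t\in\C$ with $(\operatorname{Re}t,\operatorname{Im}t,0,...,0)\in\R^n$.

\begin{proposition}\label{prop: compare}
Let $P$ be admissible. For $0<|t|\ll\epsilon\ll1$ the inclusion $F_\epsilon(t)\subset F^\C_\epsilon(t)$ of the Milnor fibre of $P$ into that of $f$ is a homotopy equivalence.
\end{proposition}
\begin{proof}
Fix a small $\epsilon_1$ and let $\eta=\eta(\epsilon_1)$ be as in Theorem~\ref{thm: fibration} for $P$. Let $\epsilon<\epsilon_1/4$ be so small that $\|P\|\leq\eta/2$ on $B_{4\epsilon}$. For small $t\neq0$ put
$$G=\big\{x\in B_{\epsilon_1}\ \big|\ f(x)=t,\ \|(P_3,...,P_n)(x)\|\leq\eta/2\big\}.$$
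This is a bundle over an $(n-2)$-disc with fibre $F_{\epsilon_1}(t)$. Hence the inclusions $F_\epsilon(t)\subset F_{\epsilon_1}(t)\subset G$ are homotopy equivalences. Now consider
$$F_\epsilon(t)\overset{\iota}{\longrightarrow}F^\C_\epsilon(t)\overset{r_1}{\longrightarrow}G\overset{\iota'}{\longrightarrow}F^\C_{\epsilon_1}(t),$$
where $\iota,\iota'$ are inclusions. The map $r_1\circ\iota$ is the inclusion, and $\iota'\circ r_1$ is homotopic to the inclusion. Both are thus homotopy equivalences. So $r_1$ has a left and a right homotopy inverse. It follows that $r_1$, and then $\iota$, is a homotopy equivalence.
\end{proof}

\begin{proposition}\label{prop: index}
Let $P\colon(\R^m,0)\to(\R^n,0)$ be admissible. Then $m$ is even. If $n\geq3$ then $\ind\nabla P_1=1$.
\end{proposition}
\begin{proof}
Let $F$ be the Milnor fibre of $P$, and let $T\colon F\to F$ be the monodromy along a small circle about $0$ in $\C\subset\R^n$. The inclusions of Proposition~\ref{prop: compare} form a map of bundles over this circle. They therefore identify $T$ with the monodromy of $f$ on homology. By Theorem~\ref{thm: acampo} we get
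$$\Lambda(T)=0\qquad\text{and}\qquad\Lambda(T^{-1})=\overline{\Lambda(T)}=0.$$

If $n\geq3$ the circle is contractible in the punctured ball of $\R^n$. Then $T$ is homotopic to the identity and $\chi(F)=\Lambda(T)=0$. Both claims now follow from Theorem~\ref{thm: ADD}.

Suppose that $n=2$ and $m$ is odd. Then $F$ is a compact oriented manifold of odd dimension, so $\chi(\partial F)=2\chi(F)=2$ by Theorem~\ref{thm: ADD}. The bundle of boundaries extends over the disc. Hence $T$ can be taken to be an orientation preserving diffeomorphism that is the identity on $\partial F$. By the exact sequence of the pair, its Lefschetz number on $H_*(F,\partial F)$ is $\Lambda(T)-\chi(\partial F)=-2$. By Poincar\'e--Lefschetz duality the same number equals $-\Lambda(T^{-1})=0$, a contradiction.
\end{proof}

\section{A non-linear Adams--Lax--Phillips theorem}\label{sec: ALP}

In this section $P$ is as in Theorem~\ref{thm: ALP}. For $a\in S^{n-1}$ and $x\in B$ define
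$$V(a,x)=(K+1)\,\|x\|\,\frac{\nabla P_a(x)}{\|\nabla P_a(x)\|},\qquad V(a,0)=0.$$
The map $V$ is continuous and odd in $a$. Since $S^{n-1}$ is connected, every $V(a,\cdot)$ has index $\pm1$.

We call a vector bundle $E$ of rank $m$ over a finite complex \emph{$J$-trivial} if, for some $l$, the sphere bundle of $E\oplus\R^l$ is fibre homotopy trivial. By \cite{Dol55} it suffices to find a fibre preserving map from the trivial $S^{m+l-1}$-bundle to $(E\oplus\R^l)\setminus0$ of degree $\pm1$ on each fibre. Let $L$ be the tautological line bundle over $\RP^{n-1}$.

\begin{theorem}[\cite{Ada62,Ada65}]\label{thm: adams}
The bundle $mL=L\oplus\cdots\oplus L$ over $\RP^{n-1}$ is $J$-trivial if and only if $\delta(n)$ divides $m$.
\end{theorem}

Being odd in $a$, the map $V$ descends to a fibre preserving map $\RP^{n-1}\times\partial B\to mL\setminus0$ of degree $\pm1$. So $\delta(n)$ divides $m$. This proves Theorem~\ref{thm: ALP} for $n\equiv1,2,3,5\bmod8$.

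The cases $n\equiv7,0\bmod8$ reduce to $n\equiv6\bmod8$ by dropping the last one or two components of $P$, which changes neither the hypotheses nor $\um(n)$. For the rest of the section we thus assume
$$n\equiv4\ \text{ or }\ n\equiv6\pmod8.$$
We will extend the trivialisation of $mL$ from the points of $S^{n-1}$ to a family of circles in $S^{n-1}$.

\subsection{A space of circles}\label{sec: circles}

Let $q=3$ if $n\equiv4$ and $q=4$ if $n\equiv6\bmod8$. Let $Y$ be the compact space of pairs $y=(c,e)$, where $e\colon\R^2\to\R^q\subset\R^n$ is a linear isometric embedding and $c\in\R^n$ is orthogonal to $e(\R^2)$ with $\|c\|\leq1$. Each pair defines a loop
$$\gamma_y\colon S^1\to S^{n-1},\qquad\gamma_y(\zeta)=c+\sqrt{1-\|c\|^2}\;e(\zeta).$$
It has speed at most $1$, and it is constant if $\|c\|=1$. The group $O(2)$ acts freely on $Y$ by
$$\sigma\cdot(c,e)=(\det\sigma\cdot c,\ \det\sigma\cdot e\circ\sigma^{-1}),$$
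and we have
\begin{equation}\label{eq: equiv}
\gamma_{\sigma y}(\zeta)=\det\sigma\cdot\gamma_y(\sigma^{-1}\zeta).
\end{equation}

Let $D=Y/O(2)$ and let $L\to D$ be the line bundle associated to the representation $\det$. Let $\omega$ be the tautological bundle over the Grassmannian $G_2(\R^q)$ of unoriented planes, and let $\omega^\perp$ be its complement in $\R^n$. Then $L$ is the pullback of $\Lambda^2\omega$, and $D$ is the disc bundle of
$$\nu=\omega^\perp\otimes\Lambda^2\omega.$$
On $\partial D$ the bundle $L$ is the pullback of the tautological line bundle under $[c,e]\mapsto[c]\in\RP^{n-1}$. We glue along this map and obtain a space
$$X=D\cup_{\partial D}\RP^{n-1}$$
with a line bundle, again denoted $L$. The following is shown in Appendix~\ref{app}.

\begin{proposition}\label{prop: X}
If $mL$ is $J$-trivial over $X$, then $\um(n)$ divides $m$.
\end{proposition}

\subsection{The periodic problem}

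We give loops $x\colon S^1\to\R^m$ the $H^1$-norm, taken with respect to the measure of total mass one. Fix $\rho>0$ so that all loops of norm at most $\rho$ take values in $B$. Let $E_N$ be the space of $\R^m$-valued trigonometric polynomials of degree at most $N$, and let $\Pi_N$ be the $L^2$-orthogonal projection onto it. For $x\in E_N$ with $\|x\|_{H^1}\leq\rho$ define the following elements of $E_N$:
\begin{align*}
\Phi_y(x)&=\Pi_NV(\gamma_y,x)-\dot x,&&y\in Y,\\
\Phi^s_c(x)&=\Pi_0V(c,x)+s\,(\Pi_N-\Pi_0)V(c,x)-\dot x,&&c\in S^{n-1},\ s\in[0,1].
\end{align*}

\begin{lemma}\label{lemma: galerkin}
If $N$ is large enough, none of the maps $\Phi_y$, $\Phi^s_c$ has a zero with $\|x\|_{H^1}=\rho$.
\end{lemma}
\begin{proof}
First let $x\colon S^1\to B$ solve $\dot x=V(\gamma,x)$ for some $\gamma=\gamma_y$. By (\ref{eq: loj}):
$$\frac{d}{d\theta}\langle\gamma,P(x)\rangle=\langle\dot\gamma,P(x)\rangle+(K+1)\|x\|\,\|\nabla P_\gamma(x)\|\geq\|x\|\,\|\nabla P_\gamma(x)\|.$$
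The left-hand side has integral zero, so $x\equiv0$.

Now suppose that $\Phi_{y_N}(x_N)=0$ with $\|x_N\|_{H^1}=\rho$ for a sequence $N\to\infty$. Along a subsequence $y_N\to y$, and $x_N\to x$ uniformly. Then
$$\dot x_N=\Pi_NV(\gamma_{y_N},x_N)\longrightarrow V(\gamma_y,x)\quad\text{in }L^2.$$
So $x_N\to x$ in $H^1$. The limit has norm $\rho$ and solves $\dot x=V(\gamma_y,x)$, which we have just excluded.

A zero of $\Phi^s_c$ satisfies $\Pi_0V(c,x)=0$, since the other two terms have mean zero. The same compactness argument thus produces a loop of norm $\rho$ with
$$\Pi_0V(c,x)=0,\qquad\dot x=sV(c,x).$$
If $s>0$ then $P_c(x)$ is non-decreasing, and strictly increasing wherever $x\neq0$. If $s=0$ then $x$ is a constant with $V(c,x)=0$. In both cases $x\equiv0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: ALP}}

By Proposition~\ref{prop: X} it remains to show that $mL$ is $J$-trivial over $X$. Fix $N$ as in Lemma~\ref{lemma: galerkin}. The group $O(2)$ acts isometrically on $E_N$ by $(\sigma x)(\zeta)=x(\sigma^{-1}\zeta)$. A reflection reverses the sign of the derivative. By (\ref{eq: equiv}) and the oddness of $V$ it also reverses the sign of the other term, so
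$$\Phi_{\sigma y}(\sigma x)=\det\sigma\cdot\sigma\Phi_y(x).$$
In other words $\Phi$ is equivariant as a map to $E_N\otimes\det$.

Split $E_N=\R^m\oplus W$ into the constant loops and those of mean zero, and write $x=x_0+x_+$. The map $-\frac d{d\theta}\colon W\to W\otimes\det$ is an isomorphism of representations. We use it to identify
$$E_N\otimes\det\cong(\R^m\otimes\det)\oplus W.$$
Let $\mathcal W\to D$ be the bundle associated to $W$. Choose a bundle $\mathcal W'$ and an isometric trivialisation $\mathcal W\oplus\mathcal W'\cong\R^l$. Then
$$\Psi(x,v)=(\Phi_y(x),v),\qquad v\in\mathcal W',\quad\|x\|_{H^1}^2+\|v\|^2=\rho^2,$$
is a fibre preserving map over $D$ from the trivial $S^{m+l-1}$-bundle to $mL\oplus\R^l$. It has no zeros by Lemma~\ref{lemma: galerkin}.

Over $\partial D$ the loops are constant and $\Phi_y=\Phi^1_c$. We deform this to $\Phi^0_c$ through the maps $\Phi^s_c$, and continue with
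$$x\mapsto\Pi_0V(c,x_0+sx_+)-\dot x_+,$$
where $s$ decreases from $1$ to $0$. A zero of the last map has $x_+=0$, and then $x_0=0$. Both homotopies are equivariant. Hence $\Psi|_{\partial D}$ is homotopic, through fibre preserving maps without zeros, to
$$(x_0,w)\mapsto(V(c,x_0),w),\qquad w=(x_+,v)\in\R^l.$$
This map is pulled back from $\RP^{n-1}$ and has degree $\pm1$. Inserting the homotopy in a collar of $\partial D$ gives a fibre preserving map over all of $X$. As $X$ is connected it has degree $\pm1$ on every fibre. So $mL$ is $J$-trivial over $X$.\qed

\section{Proofs of the main theorems}\label{sec: proofs}

\begin{proof}[Proof of Theorem~\ref{thm: analytic}]
Let $c$ be the co-dimension of $C_\varphi$ at some point. Proposition~\ref{prop: slice} provides an admissible germ $P\colon(\R^c,0)\to(\R^n,0)$. By Proposition~\ref{prop: index} the number $c$ is even, which is the claim for $n=2$.

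For $n\geq3$ the same proposition gives $\ind\nabla P_1=1$. Every real analytic function $u$ with $u(0)=0$ satisfies $|u(x)|\leq2\|x\|\,\|\nabla u(x)\|$ near $0$, see \cite{BL71}. Applying this to the components of $P$ and using (A1) we obtain (\ref{eq: loj}). So $\um(n)$ divides $c$ by Theorem~\ref{thm: ALP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: smooth}]
Let $x$ be a critical point. By Theorem~\ref{thm: symbol} it has finite order $k\geq2$, and the symbol $Q$ is a non-constant weakly horizontally conformal polynomial. The cone $C_Q$ contains $0$, so Theorem~\ref{thm: analytic} gives
$$0\leq\dim C_Q\leq m-\um(n).$$
This proves (i), where the last statement is Ehresmann's theorem. If $m=\um(n)$ then $C_Q=\{0\}$. In a chart centred at $x$ we then have $\|d\varphi(v)\|\geq\mathrm{const}\cdot\|v\|^{k-1}$ for small $v$, which proves (ii).

For (iii) consider the linear space $Z=\{v\mid\partial_vQ\equiv0\}$. For $v\in Z$ one has $dQ(v)=dQ(0)=0$. So $Z\subset C_Q$, and $Z$ has co-dimension at least $\um(n)$. In charts, the partial derivatives of order $k-1$ of the components of $\varphi$ vanish at all points of order $k$. The common kernel of their differentials at $x$ is $Z$. We can thus select $\um(n)$ of them with independent differentials at $x$. Near $x$ their zero set is a submanifold of co-dimension $\um(n)$ containing all points of order $k$. For each $k$ countably many such neighbourhoods suffice.
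\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: bernstein}]
Example~\ref{ex: clifford} shows that (i) implies (ii). Conversely let $P\colon\R^m\to\R^n$ be a harmonic morphism that is not affine. By Theorem~\ref{thm: ABB} it is a polynomial, of some degree $k\geq2$. Compare the terms of degree $2k-2$ in
$$\langle\nabla P_i,\nabla P_j\rangle=\delta_{ij}\|\nabla P_1\|^2.$$
This shows that the homogeneous part of degree $k$ is weakly horizontally conformal. It is non-constant and critical at $0$, so $m\geq\um(n)$ by Theorem~\ref{thm: analytic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: spheres}]
The first sentence of (i) follows from Theorem~\ref{thm: analytic} and Example~\ref{ex: clifford}. A polynomial $P$ as in (i) is admissible, so for $n\geq3$ we have $\ind\nabla P_1=1$. If $P$ had odd degree then $\nabla P_1$ would be an even map, and even self-maps of a sphere have even degree.

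An eigenfunction as in (ii) is the restriction of a homogeneous polynomial harmonic morphism $P\colon\R^m\to\C$ with $m$ odd \cite{Rie25}. By Euler's identity $C_P\subset P^{-1}(0)$. As $0$ is a regular value on the sphere, $C_P\subset\{0\}$. By (i) the set $C_P$ is empty, so $P$ is linear.
\end{proof}

\begin{remark}
Our arguments determine the dimensions of critical sets, but they do not give a normal form. In particular we do not know whether an isolated critical point must have order $2$ if $n\geq3$.
\end{remark}

\appendix
\section{The K-theory of the space of circles}\label{app}

Here we prove Proposition~\ref{prop: X}, using the notation of Section~\ref{sec: circles}. Put $A=\RP^{n-1}$. The quotient $X/A$ is the Thom space of $\nu$, so the pair $(X,A)$ has cells only in dimensions $n-2,...,d$, where
$$d=\begin{cases}n&\text{if }n\equiv4\bmod8,\\ n+2&\text{if }n\equiv6\bmod8.\end{cases}$$
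Up to homotopy $X$ is a complex of dimension $d$. In both cases $4$ divides $d$, and
$$\delta(d+1)=2\delta(n)=\um(n).$$
Let $p\colon X\to\RP^d$ be a classifying map for $L$ that extends the inclusion of $A$. We write $w=w_1(L)$ and $w_i=w_i(\omega)$.

\begin{lemma}\label{lemma: mod2}
The map $p^*\colon H^d(\RP^d,A;\Z/2)\to H^d(X,A;\Z/2)$ is non-zero.
\end{lemma}
\begin{proof}
The odd function $c\mapsto c$ on $S^{n-1}$ is a nowhere vanishing section of $nL$ over $A$. The mod $2$ Euler class of $nL$ relative to this section lies in $H^n(\RP^d,A;\Z/2)$.

Over $D$ the section extends by $[c,e]\mapsto c$. In the splitting $nL=\nu\oplus(\omega\otimes L)$ this is the tautological section of the first summand. So the relative Euler class pulls back to $U\cdot w_2(\omega\otimes L)=U\cdot w_2$, where $U$ is the Thom class of $\nu$. Multiplying by $w^{d-n}$ we see that $U\cdot w_2w_1^{d-n}$ lies in the image of $p^*$.

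On $G_2(\R^3)=\RP^2$ we have $w_2=w_1^2\neq0$. On $G_2(\R^4)$ the relations are $w_1^3=0$ and $w_1^2w_2=w_2^2$, so $w_1^2w_2$ generates $H^4$. The class is therefore non-zero in both cases.
\end{proof}

From now on all KO-groups and all integral cohomology groups are localised at $2$. We put $\ell=L-1$ and use the following facts from \cite{Ada62,Ada65}.
\begin{enumerate}[label=(K\arabic*)]
\item $\widetilde{KO}(\RP^{j-1})$ is cyclic of order $\delta(j)$ with generator $\ell$, and $\psi^3\ell=\ell$.
\item The Adams operation $\psi^3$ acts on $\widetilde{KO}(S^{4j})$ as multiplication by $3^{2j}$.
\item If $8$ divides $m$, then $mL$ has a KO-theoretic Thom class $U_{KO}$, and
$$\psi^3U_{KO}=\Big(3^{m/2}+\frac{3^{m/2}-1}2\,\ell\Big)U_{KO}.$$
\end{enumerate}

\begin{lemma}\label{lemma: KO}
Let $\Gamma=H^d(X,A;\Z)$.
\begin{enumerate}
\item $\Gamma$ embeds in $KO(X,A)$ as the subgroup of filtration $d$, and $\psi^3$ acts on it as $3^{d/2}$.
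\item If $n\equiv6\bmod8$ then $KO(X,A)=\Gamma$. If $n\equiv4\bmod8$ then $2\,KO(X,A)\subset\Gamma$, and $\Gamma$ is torsion free.
\item The kernel of $j\colon KO(X,A)\to KO(X)$ is contained in $2\Gamma$. There is an element $\beta\in\Gamma\setminus2\Gamma$ with $j(\beta)=\delta(n)\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Atiyah--Hirzebruch spectral sequence, recalling that $KO^{-i}(\mathrm{pt})=0$ for $i\equiv3,5,6,7\bmod8$. The differentials arriving in $\Gamma$ start from subquotients of the groups
$$H^i(X,A;KO^{-i-1}(\mathrm{pt})),\qquad n-2\leq i\leq d-2.$$
All of these coefficient groups vanish. The classes of filtration $d$ come from a wedge of $d$-spheres, so with (K2) this proves the first point.

The only other possible contribution to $KO(X,A)$ comes from $H^{n-2}(X,A;KO^{2-n}(\mathrm{pt}))$. Since $n$ is even we have $w_1(\nu)=w_1\neq0$. For $n\equiv6$ the coefficients are $\Z$, and the group vanishes because $\nu$ is not orientable. For $n\equiv4$ the coefficients are $\Z/2$. In this case $\Gamma$ is the top cohomology of $\RP^2$ with coefficients in the orientation system, which is free of rank one. This proves the second point.

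The same spectral sequence shows that $KO(\RP^d,A)=H^d(\RP^d,A;\Z)$. This group is cyclic; let $\alpha$ be a generator and $\beta=p^*\alpha\in\Gamma$. Then $\beta\notin2\Gamma$ by Lemma~\ref{lemma: mod2}. By (K1) the kernel of $KO(\RP^d)\to KO(A)$ is $\{0,\delta(n)\ell\}$. So $\alpha$ maps to $\delta(n)\ell$, and the image of the coboundary $KO^{-1}(A)\to KO(\RP^d,A)$ is generated by $2\alpha$. By naturality the image of the coboundary for $(X,A)$ is generated by $2\beta$. This image is the kernel of $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: X}]
Restricting to $A$ and applying Theorem~\ref{thm: adams}, we find that $\delta(n)$ divides $m$. Suppose for a contradiction that $m$ is an odd multiple of $\delta(n)$.

If $n=4$ then $w_4(mL)=w^4$. The generator $w^3$ of $H^3(A;\Z/2)$ extends to $X$, so $H^4(X,A;\Z/2)$ injects into $H^4(X;\Z/2)$. By Lemma~\ref{lemma: mod2} we get $w^4\neq0$. But the Stiefel--Whitney classes of a $J$-trivial bundle vanish in positive degrees.

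Now let $n\geq6$, so that $8$ divides $m$. Under the trivialisation $U_{KO}$ pulls back to $u$ times the Thom class of the trivial bundle, where $u\in KO(X)$ has rank $\pm1$. After a change of sign the rank is $1$. By (K2) and (K3):
$$3^{m/2}(\psi^3u-u)=\frac{3^{m/2}-1}2\,\ell\,u.$$
As $m/2$ is even, the integers $(3^{m/2}-1)/2$ and $m$ are divisible by the same power of $2$. Since $2\delta(n)\ell=0$, the right-hand side equals $\delta(n)\ell u=j(\beta)u$. The class $j(\beta)$ has the top filtration $d$, so it annihilates $u-1$. Hence
$$3^{m/2}(\psi^3u-u)=j(\beta).$$
By (K1) we can write $u=1+r\ell+j(v)$ with $r\in\Z$ and $v\in KO(X,A)$, and $\psi^3$ fixes $1+r\ell$. By point 3 of Lemma~\ref{lemma: KO} we then have $3^{m/2}(\psi^3v-v)\in\beta+2\Gamma$, so that
\begin{equation}\label{eq: odd}
\psi^3v-v\in\Gamma\setminus2\Gamma.
\end{equation}

If $n\equiv6\bmod8$ then $v\in\Gamma$, and $\psi^3v-v=(3^{d/2}-1)v\in2\Gamma$. If $n\equiv4\bmod8$ then $2v\in\Gamma$, and
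$$2(\psi^3v-v)=(3^{d/2}-1)\,2v\in8\Gamma.$$
As $\psi^3v-v$ lies in the torsion free group $\Gamma$, it follows that $\psi^3v-v\in4\Gamma$. Both cases contradict (\ref{eq: odd}).
\end{proof}

\end{document}
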